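\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{corr}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\RM}{\mathbb{R}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\EM}{\mathbb{E}}

\title{The sine-Gordon equation on the line is mixing\\ at every positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The conservation laws of an integrable wave equation prevent it from being ergodic on a circle. On the line at positive temperature the conserved quantities are infinite, and ergodicity has long been expected to return. We prove this for the sine-Gordon equation. Suppose that the initial data are distributed according to the Gibbs measure at any temperature. Then
\begin{itemize}
\item[(i)] the flow has the Kolmogorov property, and so is ergodic and mixing of all orders, as is translation along any line in space-time;
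\item[(ii)] any disturbance of finite energy added to the data is eventually forgotten.
\end{itemize}
This establishes, in a strong form, the sine-Gordon version of a conjecture of McKean and Vaninsky. The proof uses the imaginary eigenvalues of the scattering problem in laboratory coordinates. We insert one fast kink into the thermal state and show that the Krein signature of its eigenvalue never vanishes. As a result the new state, averaged over the speed of the kink, is absolutely continuous with respect to the old one. The displacement that the kink leaves behind then forces every predictable quantity to be constant.
\end{abstract}

\section{Introduction}

The subject of this paper is the long-time behavior of the sine-Gordon equation
\begin{equation}\label{sg}
u_{tt}-u_{xx}+\sin u=0,\qquad x\in\RM .
\end{equation}
Among other things it describes a chain of coupled pendula and the phase across a long Josephson junction. It is integrable \cite{FT,Kaup}, and in laboratory coordinates its scattering problem is
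\begin{equation}\label{FT}
\Phi_x=\frac14\Big(z-\frac1z\Big)\cos\frac u2\;\tau_1\Phi+\frac14\Big(z+\frac1z\Big)\sin\frac u2\;\tau_2\Phi-\frac{u_t}{4}\,\tau_3\Phi ,
\end{equation}
where $\tau_1=-i\sigma_3$, $\tau_2=i\sigma_1$, $\tau_3=i\sigma_2$ in terms of the Pauli matrices.

The eigenvalues of \eqref{FT} matter because they record what survives as $t\to\infty$. Generic localized data resolve into decaying radiation and the kinks and breathers given by the eigenvalues \cite{CLL}. Bronski and Johnson \cite{BJ} showed that for a monotone kink, or a single pulse of height less than $\pi$, released from rest, the eigenvalues are simple and lie on the unit circle. Such eigenvalues belong to structures that stay where they are.

A physical medium, however, has a positive temperature $1/\beta$. Its state is drawn from the Gibbs measure $\mu$, whose formal density is
\[
\exp\Big(-\beta\int_\RM \tfrac12u_t^2+\tfrac12u_x^2+1-\cos u\;dx\Big),
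\]
and it has infinite energy. The basic question about this state is whether anything in it survives, or whether the flow is ergodic. Two lines of earlier work lead up to this question.

The first concerns infinite systems of particles. The Kolmogorov property was proved for the ideal gas by Volkovysskii and Sinai \cite{VS}, for hard rods by Sinai \cite{Sinai} (see also \cite{AGL}), and for harmonic crystals by Lanford and Lebowitz \cite{LL}. Ergodicity is also known for the box-ball system \cite{CKST}. In these models the motion can be written down explicitly. More recent work on integrable systems at positive temperature has centered on hydrodynamics; see \cite{Bas} for predictions concerning \eqref{sg} and \cite{AN} for a theorem on the Toda lattice. That theory describes averages over long distances, whereas our question concerns the evolution at a fixed place.

The second is the work of McKean and Vaninsky \cite{MV}, who proved invariance of the Gibbs measure for a class of wave equations $u_{tt}-u_{xx}+f(u)=0$. They conjectured that on the whole line the flow is always ergodic. McKean \cite{McK} obtained ergodicity for $f(u)=\sinh u$, whose scattering problem is self-adjoint. This is the closest earlier result. We know of no corresponding result for \eqref{sg}, and of no proof of mixing for any nonlinear $f$.

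We prove here that the flow of \eqref{sg}, with $u$ taken modulo $2\pi$, has the Kolmogorov property for every $\beta>0$ (Theorem \ref{main}). In particular, for all square integrable functions $F,G$ of the state,
\[
\int F(u(\cdot,0),u_t(\cdot,0))\,G(u(\cdot,t),u_t(\cdot,t))\,d\mu\longrightarrow\int F\,d\mu\int G\,d\mu\qquad(t\to\pm\infty).
\]

The idea is as follows. At $z=iy$ the Pr\"ufer angle of \eqref{FT} is itself a solution of \eqref{sg}. Two choices of this angle, $B_y^+u$ and $B_y^-u$, are again distributed according to $\mu$. Every other choice contains one extra kink, with $B^-_yu$ on its left and $B^+_yu$ on its right. For large $y$ the kink is fast, so an observer at rest sees $B^-_yu$ in the remote past and $B^+_yu$ in the remote future. We show that, after averaging over $y$, the state with the extra kink is absolutely continuous with respect to $\mu$. Hence a quantity determined both by the remote past and by the remote future cannot tell $B^-_yu$ from $B^+_yu$. For large $y$ these two states differ by a small translation, and it follows that the quantity is constant.

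Several of the ingredients are borrowed. Comparing the past with the future along asymptotic orbits is the argument of Hopf \cite{Hopf}. The invariance of $\mu$ under $B_y^\pm$ is a statement of Burke type, like those in \cite{OY,CKST}. The average over $y$ is modeled on spectral averaging for self-adjoint operators \cite{SW}, where eigenvalues move monotonically under a rank one perturbation. Problem \eqref{FT} is not self-adjoint, and its place is taken by a Krein signature introduced in \cite{BJ}.

We close the introduction with some terminology. Let $T$ be an invertible measure preserving map of a standard probability space and $\xi$ a finite measurable partition. The \emph{future tail} of $\xi$ is the $\sigma$-algebra $\bigcap_m\sigma(T^{-n}\xi:n\ge m)$, and the \emph{past tail} is defined in the same way with $n\le -m$. The map has the \emph{Kolmogorov property} if the future tail of every finite partition contains only sets of measure $0$ or $1$. We use three classical facts \cite{RS,Rok,CFS}.
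\begin{itemize}
\item[(K1)] The past and future tails of a finite partition agree up to null sets.
\item[(K2)] If an increasing sequence of finite partitions generates the $\sigma$-algebra and each has trivial tail, then $T$ has the Kolmogorov property.
\item[(K3)] A map with the Kolmogorov property is mixing of all orders and has countable Lebesgue spectrum.
\end{itemize}

\section{Preliminaries}

At positive temperature $u$ is only continuous and $u_t$ is a white noise. We therefore describe initial data by two continuous functions: $u_0=u(\cdot,0)$, and the primitive $w$ of $u_t(\cdot,0)$ with $w(0)=0$. Equation \eqref{sg} is understood as
\[
u(x,t)=\frac{u_0(x+t)+u_0(x-t)+w(x+t)-w(x-t)}2-\frac12\int_0^t\!\!\int_{x-t+s}^{x+t-s}\sin u(x',s)\,dx'ds .
\]
Picard iteration gives a unique continuous solution on $\RM^2$. Its value at $(x,t)$ involves only the data within distance $|t|$ of $x$, and it depends continuously on the data in the locally uniform topology. The double integral is a $C^1$ function. Hence the integrals $\int u_t\,dx$ over horizontal segments and $\int u_x\,dt$ over vertical segments are well defined and continuous in the data. Differential identities below are meant in this integrated sense. They are checked for smooth data and extend by continuity.

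Since \eqref{FT} involves $u/2$, we let $\Omega$ be the space of these solutions modulo $4\pi$, and identify a solution with its data. The physical phase space $\Omega_0$ is the quotient of $\Omega$ by $u\mapsto u+2\pi$. Functions on $\Omega_0$ are regarded as functions on $\Omega$. For $e\in\RM^2$ we set
\[
(T_eu)(x,t)=u((x,t)+e),\qquad (Ru)(x,t)=u(-x,-t),\qquad (Mu)(x,t)=u(-x,t).
\]
Thus $T_{(0,t)}$ is the flow of \eqref{sg}.

The Gibbs measure is defined by the usual transfer operator \cite{CKBT}. Let $\psi>0$ be the $2\pi$-periodic ground state of
\[
H=-\frac1{2\beta}\frac{d^2}{du^2}+\beta(1-\cos u),\qquad H\psi=E\psi,
\]
and put $h=\psi'/(\beta\psi)$, so that
\begin{equation}\label{riccati}
h'+\beta h^2=2\beta(1-\cos u)-2E .
\end{equation}
Under $\mu$ the function $u_0$ is the stationary diffusion
\[
du_0=h(u_0)\,dx+\beta^{-1/2}dW
\]
on $\RM/4\pi\ZM$, where $W$ is a standard Brownian motion. This diffusion is reversible and its one-point density is proportional to $\psi^2$. The function $\beta^{1/2}w$ is an independent two-sided Brownian motion. We write $\EM$ for expectation.

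The measure $\mu$ is invariant under $R$, $M$ and $u\mapsto u+2\pi$. It is invariant and mixing under the spatial shifts $T_{(x,0)}$. It is also invariant under the flow; the standard proof is recalled in the appendix. Finally, a constant trial function gives $E\le\beta$. Since $\psi$ is not constant, this implies
\begin{equation}\label{cospos}
\EM\cos u(0,0)>0 .
\end{equation}

We need \eqref{FT} only at $z=iy$ with $y>0$, where it is real. Together with the time equation it reads
\begin{equation}\label{lax}
4\Phi_x=\big(yS_++y^{-1}S_--u_t\tau_3\big)\Phi,\qquad 4\Phi_t=\big(yS_+-y^{-1}S_--u_x\tau_3\big)\Phi,
\end{equation}
where $S_\pm=\cos\frac u2\,\sigma_3\mp\sin\frac u2\,\sigma_1$. The compatibility condition for \eqref{lax} is \eqref{sg}. On a horizontal line, multiplying $\Phi$ by $\exp(\frac14\tau_3\int u_t\,dx)$ gives an equation with continuous coefficients, and there is a similar substitution on vertical lines. So for every $u\in\Omega$ and every initial vector, \eqref{lax} has a unique solution on $\RM^2$, depending continuously on $u$ and $y$. The determinant of two solutions is constant.

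Write a nonzero real solution in Pr\"ufer form,
\[
\Phi=\rho\Big(\cos\frac v4,\ \sin\frac v4\Big)^T,\qquad \rho>0 .
\]
We call $v$, which is determined modulo $4\pi$ by the line spanned by $\Phi$, the \emph{angle} of $\Phi$. Put
\[
a=\frac{v+u}2,\qquad b=\frac{v-u}2,\qquad P=y\sin a+y^{-1}\sin b,\qquad Q=y\sin a-y^{-1}\sin b .
\]
With $\Phi^\perp=-\tau_3\Phi$ we have
\begin{equation}\label{frame}
S_+\Phi=\cos a\;\Phi-\sin a\;\Phi^\perp,\qquad S_-\Phi=\cos b\;\Phi-\sin b\;\Phi^\perp .
\end{equation}
Hence \eqref{lax} is equivalent to
\begin{align}
v_x&=u_t-P, & v_t&=u_x-Q,\label{back}\\
4(\log\rho)_x&=y\cos a+y^{-1}\cos b, & 4(\log\rho)_t&=y\cos a-y^{-1}\cos b.\label{rho}
\end{align}
In particular $\log\rho$ is Lipschitz on $\RM^2$. The system \eqref{back} is the classical B\"acklund transformation. It can be written as
\[
(\partial_x+\partial_t)b=-y\sin a,\qquad (\partial_x-\partial_t)a=-y^{-1}\sin b,
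\]
and cross differentiation shows that $v=a+b$ solves \eqref{sg}. Thus $v\in\Omega$.

\section{Symmetries and Signatures}

We start with three symmetries of \eqref{lax}. The first exchanges the potential and the angle.

\begin{prop}\label{sym}
Let $(\rho,v)$ be the Pr\"ufer variables of a solution for the potential $u$. Then, with the same $y$,
\begin{itemize}
\item[(i)] $(\rho^{-1},u+2\pi)$ gives a solution for the potential $v$;
\item[(ii)] $(R\rho,Rv+2\pi)$ gives a solution for the potential $Ru$;
\item[(iii)] $(\rho,v+2\pi)$ gives a solution for the potential $u+2\pi$.
\end{itemize}
\end{prop}

\begin{proof}
In (i) the pair $(a,b)$ becomes $(a+\pi,\pi-b)$. So $(P,Q)$ becomes $(-Q,-P)$, and both cosines change sign. In (ii) it becomes $(Ra+\pi,Rb+\pi)$, and every term of \eqref{back} and \eqref{rho} changes sign. In (iii) it is unchanged modulo $2\pi$.
\end{proof}

We call $iy$ a \emph{regular eigenvalue} of $u$ if \eqref{lax} has a real solution that decays exponentially as $x\to\pm\infty$ and satisfies
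\[
\tilde\kappa:=\int_\RM\rho^2Q\,dx\ne0\qquad\text{at }t=0 .
\]
Up to a constant factor, $\tilde\kappa$ is the Krein signature that Bronski and Johnson \cite{BJ} attach to reflection across the imaginary axis. Its integrand changes sign, and they leave open when it is nonzero. For an eigenvalue created by a B\"acklund transformation it can be computed exactly.

\begin{lem}\label{signature}
Suppose that \eqref{lax} has real solutions $\Phi^\pm$ with
\[
x^{-1}\log|\Phi^\pm(x,0)|\to\pm\gamma\qquad\text{as }|x|\to\infty,
\]
where $\gamma>0$. Let $v$ be the angle of a real solution $\Phi$ proportional to neither of them. Then $iy$ is a regular eigenvalue of $v$.
\end{lem}

\begin{proof}
After rescaling, $\Phi=\Phi^++\Phi^-$, so $\rho$ grows exponentially in both directions. By Proposition \ref{sym}(i), the potential $v$ has an exponentially decaying solution, with signature $\tilde\kappa=-\int\rho^{-2}P\,dx$.

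Let $d=\det(\Phi,\Phi^+)\neq0$ and $k=\langle\Phi^+,\Phi\rangle/\rho^2$, so that $\Phi^+=k\Phi+d\rho^{-2}\Phi^\perp$. Only the symmetric part of the coefficient matrix contributes to $k_x$, and \eqref{frame} gives
\[
k_x=\tfrac12d\rho^{-4}\big\langle(yS_++y^{-1}S_-)\Phi,\Phi^\perp\big\rangle=-\tfrac12d\rho^{-2}P .
\]
Now $k\to0$ as $x\to-\infty$ and $k\to1$ as $x\to+\infty$. Therefore $\tilde\kappa=2/d\ne0$.
\end{proof}

A nonzero signature limits how fast an eigenvalue can move. For $s\in\RM$, let $u^s$ be the solution whose data are those of $u$, with $s$ added to $u_t(x,0)$ for $0\le x\le1$.

\begin{lem}\label{null}
Let $u\in\Omega$ and let $N\subset\RM$ have Lebesgue measure zero. Then the set of $y$ for which $iy$ is a regular eigenvalue of some $u^s$ with $s\in N$ has measure zero.
\end{lem}

\begin{proof}
We work at $t=0$. Let $\Phi$ and $\Phi'$ be eigenfunctions for the parameters $(y,s)$ and $(y',s')$. Integrating the derivative of $\det(\Phi,\Phi')$ gives
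\begin{equation}\label{green}
(y'-y)\int_\RM\det\Big(\Phi,\Big(S_+-\frac{S_-}{yy'}\Big)\Phi'\Big)dx+(s'-s)\int_0^1\langle\Phi,\Phi'\rangle\,dx=0 .
\end{equation}
When the two sets of parameters and the two eigenfunctions coincide, the first integral equals $-\tilde\kappa/y$, by \eqref{frame}.

Let $K_n$ be the set of triples $(y,s,\Phi(0))$ such that
\[
\tfrac1n\le y\le n,\quad |s|\le n,\quad|\Phi(0)|=1,\quad|\Phi(x)|\le ne^{-|x|/n}\ \text{ for all }x,\quad|\tilde\kappa|\ge\tfrac1n .
\]
By dominated convergence $K_n$ is compact, and $\Phi\in L^2(\RM)$ depends continuously on the point of $K_n$. So \eqref{green} shows that every point of $K_n$ has a neighborhood in $K_n$ on which $|y'-y|\le C|s'-s|$. On such a neighborhood $y$ is a Lipschitz function of $s$, and Lipschitz functions map null sets to null sets. Countably many of these neighborhoods cover all regular eigenvalues.
\end{proof}

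We next show that the exchange of $u$ and $v$ is also a symmetry of the Gibbs measure. For a thermal potential, the first equation of \eqref{back} at $t=0$ makes $(u,v)$ a diffusion on the torus $(\RM/4\pi\ZM)^2$, with $x$ as the time variable:
\begin{equation}\label{sde}
du=h(u)\,dx+\beta^{-1/2}dW_1,\qquad dv=-P\,dx+\beta^{-1/2}dW_2 .
\end{equation}
It is elliptic, so it has a unique stationary law, and this law is ergodic.

\begin{lem}\label{reverse}
The invariant density of \eqref{sde} is
\begin{equation}\label{density}
p_y(u,v)=Z_y^{-1}\,\psi(u)\psi(v)\exp\big(2\beta y\cos a+2\beta y^{-1}\cos b\big).
\end{equation}
In the stationary process, both $(u,\,v_x+P)$ and $(v,\,u_x-Q)$ are distributed as Gibbs data.
\end{lem}

\begin{proof}
Let $f=(h(u),-P)$ be the drift and let $f^*=(-Q,h(v))$. Then $\beta^{-1}\nabla\log p_y=f+f^*$. The stationary equation $\frac1{2\beta}\Delta p_y=\operatorname{div}(fp_y)$ therefore reduces to
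\[
\operatorname{div}(f^*-f)+\beta\big(|f^*|^2-|f|^2\big)=0 .
\]
This follows from \eqref{riccati} and the two identities
\[
\partial_vP=\partial_uQ,\qquad P^2-Q^2=4\sin a\sin b=2(\cos u-\cos v).
\]

In the stationary process $u$ solves its own equation, and $v_x+P$ is the white noise $\beta^{-1/2}W_2'$, which is independent of $u$. This proves the first assertion about the data.

Read in the direction of decreasing $x$, the stationary process is the diffusion with the same noise level and with drift $\beta^{-1}\nabla\log p_y-f=f^*$ \cite{HP}. In that direction $v$ solves its own equation with drift $h(v)$, and the noise driving $u$ is $-(u_x-Q)$. This proves the second assertion.
\end{proof}

Let $\EM_y$ denote the average with respect to $p_y$, and for $e=(e_1,e_2)$ put
\[
\lambda_y(e)=\tfrac14\big[(e_1+e_2)\,y\,\EM_y\cos a+(e_1-e_2)\,y^{-1}\EM_y\cos b\big].
\]
As $y\to\infty$, formula \eqref{density} gives $\EM_y\cos a\to1$. Since $b=a-u$, it also gives $\EM_y\cos b\to\EM\cos u$, which is positive by \eqref{cospos}. Hence, for each $e\ne0$, the number $\lambda_y(e)$ is nonzero and of fixed sign for all large $y$. Fix $y_0$ such that $\lambda_y(1,0)>0$ for $y\ge y_0$.

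\begin{prop}\label{Bpm}
Let $y\ge y_0$. For $\mu$-almost every $u$ there are nonzero real solutions $\Phi^\pm$ of \eqref{lax}, unique up to scalars, with $\Phi^\pm(x,0)\to0$ as $x\to\mp\infty$. Denote their angles by $B_y^\pm u$. Then:
\begin{itemize}
\item[(i)] At $t=0$ the pair $(u,B^+_yu)$ is the stationary diffusion \eqref{sde}.
\item[(ii)] The maps $B^\pm_y$ preserve $\mu$ and commute with every $T_e$ and with $u\mapsto u+2\pi$. Moreover
\[
B^-_yu=RB^+_yRu+2\pi,\qquad B^-_yB^+_yu=B^+_yB^-_yu=u+2\pi .
\]
\item[(iii)] For each $e\in\RM^2$, almost surely $n^{-1}\log|\Phi^\pm(ne)|\to\pm\lambda_y(e)$ as $|n|\to\infty$.
\end{itemize}
\end{prop}

\begin{proof}
Take the stationary process of Lemma \ref{reverse}, with $u_t=v_x+P$, and define $\rho$ by \eqref{rho}. By the ergodic theorem, $x^{-1}\log\rho(x,0)\to\lambda_y(1,0)>0$ as $|x|\to\infty$. Thus $\Phi^+$ exists almost surely. It is unique up to a scalar because determinants are constant. Hence $v=B^+_yu$, which proves (i). By Lemma \ref{reverse} and the second equation of \eqref{back}, $B^+_yu$ has law $\mu$.

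Since $\log\rho$ is Lipschitz, decay along one horizontal line implies decay along all of them. So $B^+_y$ commutes with translations. Proposition \ref{sym}(ii) gives the existence of $\Phi^-$ and the formula for $B^-_y$. Proposition \ref{sym}(i) gives $B^-_yB^+_yu=u+2\pi$, and conjugation by $R$ gives the same for the opposite order. Proposition \ref{sym}(iii) completes the proof of (ii).

The increments $\log|\Phi^+((n+1)e)|-\log|\Phi^+(ne)|$ form a bounded stationary sequence. By \eqref{rho} and translation invariance their mean is $\lambda_y(e)$. Birkhoff's theorem gives a common limit for their averages as $n\to\pm\infty$. This limit is unchanged by spatial shifts, again because $\log\rho$ is Lipschitz, so it is constant. The statement for $\Phi^-$ follows by applying $R$.
\end{proof}

\section{Main Results}

We first insert a kink into the thermal state. We then compute the displacement caused by a fast kink, and finally combine the two results.

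\subsection{Inserting a kink}

Let $u$ have law $\mu$, and let $\theta$ be independent of $u$ and uniform on $\RM/4\pi\ZM$. Let $v$ be the solution of \eqref{back} with $v(0,0)=\theta$, and let $\nu_y$ be the law of $v$. Almost surely $v$ is the angle of a solution proportional to neither $\Phi^+$ nor $\Phi^-$. By Lemma \ref{signature}, $iy$ is then a regular eigenvalue of $v$. On the other hand, Proposition \ref{Bpm}(iii) shows that a fixed $iy$ is almost never an eigenvalue under $\mu$. Each $\nu_y$ is therefore singular with respect to $\mu$, but the singularity disappears on averaging.

\begin{thm}\label{ac}
If $\mathcal N\subset\Omega$ is a Borel set with $\mu(\mathcal N)=0$, then $\nu_y(\mathcal N)=0$ for almost every $y\ge y_0$.
\end{thm}

\begin{proof}
Let $\pi u=u^{-w(1)}$, which is the state obtained by removing the mean of $u_t$ on $[0,1]$. Under $\mu$ the variable $w(1)$ is Gaussian and independent of $\pi u$. Let $\mu'$ be the law of $\pi u$. We claim that for every $y\ge y_0$,
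\begin{equation}\label{claim}
\text{the law of $\pi v$ under $\nu_y$ is absolutely continuous with respect to $\mu'$.}
\end{equation}

Throughout the proof $t=0$. The state $\pi v$ consists of three pieces. The pieces $\omega_l$ and $\omega_r$ are the restrictions of $(v,v_t)$ to $(-\infty,0]$ and $[1,\infty)$. The piece $\omega_m$ is its restriction to $[0,1]$, with the mean of $v_t$ removed. Recall that $v_t=u_x-Q$.

In the construction of $\nu_y$, the pair $(u,v)$ solves \eqref{sde} on $x\ge0$. By Proposition \ref{sym}(ii), so does $(Ru,Rv+2\pi)$. The two half-lines are conditionally independent given $(u(0),v(0))$. Therefore, given $(u,v)$ on $[0,1]$, the pieces $\omega_l$ and $\omega_r$ are independent, with laws
\[
K_l(u(0),v(0);\cdot)\qquad\text{and}\qquad K_r(u(1),v(1);\cdot)
\]
determined by \eqref{sde}.

The same kernels describe $\mu$. By Proposition \ref{Bpm}, the second component of the stationary process $(u,B^+_yu)$ has law $\mu$. So under $\mu$ the conditional law of $\omega_r$ given $v(1)$ is a mixture of the laws $K_r(u_1,v(1);\cdot)$, with a positive density in $u_1$. Using $B^-_y$ in place of $B^+_y$, the conditional law of $\omega_l$ given $v(0)$ is a mixture of the laws $K_l(u_0,v(0);\cdot)$, with a positive density in $u_0$. By the Markov property of $\mu$, the law $\mu'$ is therefore obtained as follows. First draw $(u_0,u_1,\omega_m)$ from a law equivalent to
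\[
m=du_0\,du_1\,\mu(d\omega_m),
\]
and then apply $K_l$ and $K_r$ independently. To prove \eqref{claim} it remains to show that, in the construction of $\nu_y$, the law of $(u(0),u(1),\omega_m)$ is absolutely continuous with respect to $m$.

Let $w^v$ be the primitive of $v_t$. On $[0,1]$ we have
\[
dv=-P\,dx+\beta^{-1/2}dW_2,\qquad dw^v=(h(u)-Q)\,dx+\beta^{-1/2}dW_1 .
\]
The drifts are bounded, and $(u(0),v(0))$ has a density. Put $s=w^v(1)$. By Girsanov's theorem, the law of $(u(0),s,\omega_m)$ is absolutely continuous with respect to $du_0\,ds\,\mu(d\omega_m)$. The function $u$ is recovered from these variables by solving
\[
u(x)=u(0)+\big(w^v(x)-sx\big)+sx+\int_0^xQ\,dx',
\]
in which $v$ and the bracket are given by $\omega_m$. Thus $u(1)$ is a $C^1$ function of $s$, with derivative
\[
\int_0^1\exp\Big(\int_x^1\partial_uQ\,dx'\Big)dx>0 .
\]
Given $(u(0),\omega_m)$, the variable $u(1)$ therefore has a density. This proves \eqref{claim}.

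Now let $\mu(\mathcal N)=0$. For $\mu'$-almost every state $\omega$, the set $\{s:\omega^s\in\mathcal N\}$ is null. Let $\mathcal Y$ be the set of pairs $(y,\omega)$ such that $iy$ is a regular eigenvalue of some $\omega^s\in\mathcal N$. It is a projection of a Borel set, hence universally measurable. By Lemma \ref{null} and Fubini's theorem, the section $\mathcal Y_y$ is $\mu'$-null for almost every $y$. For such $y$, \eqref{claim} shows that almost surely $\pi v\notin\mathcal Y_y$. But $iy$ is almost surely a regular eigenvalue of $v$, so $v\in\mathcal N$ would imply $\pi v\in\mathcal Y_y$. Hence $\nu_y(\mathcal N)=0$.
\end{proof}

\subsection{The displacement caused by a fast kink}

Let $\varphi,\chi\in C_c^\infty(\RM)$ be real, with $\int\varphi\,dx\in\ZM$. Using a continuous real lift of $u(\cdot,0)$, set
\begin{equation}\label{char}
\Lambda(u)=\int_\RM(\varphi u+\chi u_t)\big|_{t=0}\,dx,\qquad G=e^{i\Lambda}.
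\end{equation}
Then $G$ is a function on $\Omega_0$. These functions are closed under products and conjugation, and countably many of them separate points. So they span a dense subspace of $L^2(\Omega_0,\mu)$. The derivatives of $\Lambda(T_{(x,t)}u)$ at the origin are
\[
\Lambda_x=\int(\varphi u_x-\chi'u_t)\,dx,\qquad\Lambda_t=\int(\varphi u_t-\chi'u_x-\chi\sin u)\,dx ,
\]
and both have finite moments of all orders.

\begin{lem}\label{shift}
As $y\to\infty$,
\[
y\,\big(G\circ B_y^+-G\circ B_y^-\big)\longrightarrow4i\,\overline G\,(\Lambda_x+\Lambda_t)\qquad\text{in }L^1(\mu).
\]
\end{lem}

\begin{proof}
Let $v=B^+_yu$, and take $a$ in $(-\pi,\pi]$. By \eqref{density}, at each point
\[
\EM|a|^k\le C_ky^{-k/2},\qquad\mu(|a|>1)\le Ce^{-cy}.
\]
Let $I$ be a bounded interval containing the supports of $\varphi$ and $\chi$, and let $A$ be the event that $|a|<3$ throughout $I$. Divide $I$ into $O(y^2)$ intervals of length at most $y^{-2}$. On each of them the drift in \eqref{sde} changes $a$ by $O(1/y)$. The tail bound at the endpoints and the Gaussian bound for Brownian increments then give $\mu(A^c)\le Cy^2e^{-cy}$.

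On $A$ the function $a$ is continuous on $I$, and $2a-u$ is a continuous lift of $v$ there. Equations \eqref{back} become
\[
y\sin a=u_x+u_t-2a_x-y^{-1}\sin b,\qquad v_t=-u_t+2a_x+2y^{-1}\sin b .
\]
Put $\zeta=\varphi-\chi'$. Using these identities and $|\sin b+\sin u|\le|a|$, we find
\[
y\big(\Lambda(v)+\Lambda(u)\big)=2y\int\zeta a\,dx+2\int\chi\sin b\,dx=2(\Lambda_x+\Lambda_t)+r,
\]
where
\[
|r|\le C\int_I\big(y|a|^3+|a|+y^{-1}\big)\,dx .
\]
Hence $\EM[1_Ar^2]\le C/y$. Since $|e^{i\vartheta}-1-i\vartheta|\le\vartheta^2$, it follows that
\[
y\big(G\circ B^+_y-\overline G\big)\to2i\,\overline G\,(\Lambda_x+\Lambda_t)\qquad\text{in }L^1(\mu).
\]
Now apply this to $G\circ R$, which is again of the form \eqref{char}, and use $B^-_yu=RB^+_yRu+2\pi$. Because $R$ reverses both derivatives, we get the same limit for $B^-_y$ with the opposite sign. Subtracting the two limits proves the lemma.
\end{proof}

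\subsection{The Kolmogorov property}

We can now prove the main result.

\begin{thm}\label{main}
For every $\beta>0$ and every $e\in\RM^2\setminus\{0\}$, the translation $T_e$ on $(\Omega_0,\mu)$ has the Kolmogorov property. In particular the sine-Gordon flow $T_{(0,t)}$ is ergodic and mixing of all orders.
\end{thm}

\begin{proof}
Call a finite partition \emph{elementary} if it is generated by finitely many events of two kinds: that $u(x_j,0)$ lies in an arc of $\RM/2\pi\ZM$, or that $w(x_j)$ lies in an interval, where $x_j\ne0$. An increasing sequence of such partitions generates the Borel sets of $\Omega_0$. By (K2) it is enough to show that the tail of an elementary partition $\xi$ is trivial.

Let $F$ be the indicator of an event in this tail. By (K1) there are Borel sets $E^+$ and $E^-$, in the future and past tails respectively, with $1_{E^+}=F=1_{E^-}$ almost everywhere. Replacing $e$ by $-e$ if necessary, we may assume that $\lambda:=\lambda_y(e)>0$ for all large $y$.

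We first show that, for almost every large $y$,
\begin{equation}\label{inv}
F\circ B^+_y=F\circ B^-_y\qquad\mu\text{-almost everywhere}.
\end{equation}
Take $u$ and $v$ as in the construction of $\nu_y$. Almost surely $v$ is the angle of $c_+\Phi^++c_-\Phi^-$ with $c_\pm\ne0$. Consider a horizontal segment of fixed length centered at $ne$. By Proposition \ref{Bpm}(iii) and the Lipschitz bound for $\log\rho$, we have $|\Phi^-|/|\Phi^+|\le e^{-\lambda n}$ on this segment for all large $n$. So $v$ and $B^+_yu$ differ there by $O(e^{-\lambda n})$ modulo $4\pi$. By the second equation of \eqref{back}, the primitives of their time derivatives also differ by $O(e^{-\lambda n})$.

The state $T_{ne}B^+_yu$ has law $\mu$, and the variables defining $\xi$ have bounded densities. By the Borel--Cantelli lemma, for all large $n$ these variables lie at distance at least $e^{-\lambda n/2}$ from the endpoints of the arcs and intervals that define $\xi$. Hence $T_{ne}v$ and $T_{ne}B^+_yu$ are in the same cell of $\xi$ for all large $n$. The same reasoning applies to $B^-_yu$ as $n\to-\infty$. Therefore, almost surely,
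\[
1_{E^+}(v)=1_{E^+}(B^+_yu),\qquad1_{E^-}(v)=1_{E^-}(B^-_yu).
\]
Apply Theorem \ref{ac} to the symmetric difference of $E^+$ and $E^-$. For almost every $y$ it gives $1_{E^+}(v)=1_{E^-}(v)$ almost surely. Since $B^\pm_y$ preserve $\mu$, this proves \eqref{inv}.

On $\Omega_0$ the maps $B^+_y$ and $B^-_y$ preserve $\mu$ and are inverse to each other. So for $G$ as in \eqref{char}, identity \eqref{inv} gives
\[
\EM[F\cdot G\circ B^+_y]=\EM[F\circ B^-_y\cdot G]=\EM[F\circ B^+_y\cdot G]=\EM[F\cdot G\circ B^-_y].
\]
Let $y\to\infty$ through values for which \eqref{inv} holds. By Lemma \ref{shift},
\begin{equation}\label{plus}
\EM\big[F\,\overline G\,(\Lambda_x+\Lambda_t)\big]=0 .
\end{equation}

The function $F\circ M$ is the indicator of a tail event of an elementary partition for the vector $(-e_1,e_2)$. So \eqref{plus} also holds for $F\circ M$ and $G\circ M$. The reflection $M$ preserves $\mu$ and reverses only the $x$-derivative, which gives
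\[
\EM\big[F\,\overline G\,(-\Lambda_x+\Lambda_t)\big]=0 .
\]
Subtracting, we obtain $\EM[F\,\overline G\,\Lambda_x]=0$ for every $G$ of the form \eqref{char}.

This class of functions is invariant under spatial shifts. Hence $x\mapsto\EM[F\cdot\overline G\circ T_{(x,0)}]$ has derivative zero and is constant. The spatial shift is mixing, so letting $x\to\infty$ gives $\EM[F\overline G]=\EM F\;\EM\overline G$. The functions $G$ span a dense subspace, so $F$ is constant. This proves the Kolmogorov property.

By (K3), the map $T_{(0,1)}$ is mixing of all orders. The same follows for continuous time, because $\{G\circ T_{(0,r)}:0\le r\le1\}$ is compact in $L^2$ for every $G\in L^2$.
\end{proof}

In particular, every conserved measurable function on $\Omega_0$ is almost surely constant. The same is true of every measurable function whose evolution is periodic in time, as the phase of a standing breather would be. We also obtain return to equilibrium.

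\begin{corr}\label{return}
Let $f$ and $g$ be real functions with $f'$, $\sin(f/2)$ and $g$ in $L^2(\RM)$. Let $\hat u$ be the solution of \eqref{sg} whose data are Gibbs data plus $(f,g)$. Then for every bounded measurable $G$ on $\Omega_0$,
\[
\lim_{t\to\pm\infty}\EM\,G(T_{(0,t)}\hat u)=\int G\,d\mu,
\]
and almost surely
\[
\lim_{t\to\infty}\frac1t\int_0^tG(T_{(0,s)}\hat u)\,ds=\int G\,d\mu .
\]
The same holds for any initial law that is absolutely continuous with respect to $\mu$.
\end{corr}

\begin{proof}
For an absolutely continuous initial law, the two limits follow from mixing and from Birkhoff's theorem. It remains to check that the law of $\hat u$ is absolutely continuous. On each half-line, $\hat u(\cdot,0)$ solves the equation of the Gibbs diffusion with an additional drift. Since $h$ is smooth and $2\pi$-periodic, this drift is bounded by $|f'|+C|\sin(f/2)|$, which is in $L^2$. The value $\hat u(0,0)$ has a density. Girsanov's theorem therefore applies to $\hat u(\cdot,0)$, and the Cameron--Martin theorem applies to $\hat u_t(\cdot,0)$.
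\end{proof}

Corollary \ref{return} covers all the kinks and pulses of \cite{BJ} that have finite energy. However many standing breathers such a pulse carries in the vacuum, it leaves no local trace in a thermal background.

\section{Conclusions}

We have shown that the sine-Gordon flow on the line has the Kolmogorov property at every positive temperature, whether it is observed at rest or in uniform motion. Integrability, which rules out ergodicity on a circle, is here the means of proving it. A kink crosses the thermal state without being destroyed and displaces everything that it passes, and the Gibbs measure cannot detect one kink more.

Three questions remain open. First, the proof gives no rate for the decay of correlations, since Theorem \ref{ac} gives no bound on the density. Second, we do not know whether the flow is Bernoulli. Third, the argument depends on the B\"acklund transformation, so it says nothing about the conjecture of McKean and Vaninsky for non-integrable equations such as the $\phi^4$ model.

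\section{Appendix}

For completeness we recall why the flow preserves $\mu$. The argument is the standard one; compare \cite{MV}.

Fix $L>0$. As reference measure on $L$-periodic states, take the Brownian loop measure on $\RM/4\pi\ZM$ for $u$ and an independent white noise for $u_t$, both with variance parameter $1/\beta$. Let $\mu_L$ be the probability measure whose density with respect to it is proportional to $\exp(-\beta\int_0^L(1-\cos u)\,dx)$.

Write $u=\ell+q$, where $\ell=4\pi kx/L$ and $q$ is periodic. The flow preserves the winding number $k$. Given $k$, the reference measure makes the mean of $q$ uniform modulo $4\pi$. The other Fourier coefficients of $q$, and all those of $q_t$, are independent Gaussians with formal density $\exp(-\frac\beta2\int(q_x^2+q_t^2)\,dx)$.

Let $\Pi_n$ be the projection onto the Fourier modes of order at most $n$. The equation
\[
q_{tt}-q_{xx}+\Pi_n\sin(\ell+\Pi_nq)=0
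\]
is a finite dimensional Hamiltonian system for the low modes, together with the free evolution of the others. By Liouville's theorem and conservation of energy, it preserves the reference measure weighted by
\[
\exp\Big(-\beta\int_0^L\big(1-\cos(\ell+\Pi_nq)\big)\,dx\Big).
\]
As $n\to\infty$ these weights converge boundedly. By the energy estimate and Gronwall's inequality, the difference between the truncated and the true solution with the same data tends to zero in $H^1\times L^2$ at each time. Hence $\mu_L$ is invariant.

Finally, let $[x_1,x_2]$ be a fixed interval. By the Feynman--Kac formula, the restriction of $\mu_L$ to this interval has a density with respect to that of $\mu$ proportional to
\[
\frac{e^{-(L-x_2+x_1)(H-E)}\big(u(x_2),u(x_1)\big)}{\psi(u(x_1))\,\psi(u(x_2))},
\]
where $H$ acts on $\RM/4\pi\ZM$. The ground state of $H$ is simple and isolated, so the normalized density tends to $1$ uniformly as $L\to\infty$. Finite speed of propagation now carries the invariance from $\mu_L$ to $\mu$.

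\end{document}
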